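\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{oproblem}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\VV}{\mathcal{V}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\SOL}{\mathbf{SOL}}
\newcommand{\MSOL}{\mathbf{MSOL}}
\newcommand{\angl}[1]{\langle#1\rangle}

\begin{document}

\title[Almost Complete Graph Polynomials]{Graph Polynomials:\\
The $U$-Polynomial and Tutte's $V$-Function\\ Determine Almost All Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
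A graph polynomial is almost complete if it determines almost every graph up to isomorphism. Bollob\'as and Riordan conjectured in 2000 that the strong polychromate is almost complete. We prove this in two stronger forms, one for subset expansions and one for recursive definitions. First, the partition function of the Potts model with $1000$ states in an external field is almost complete. Hence so are the $U$-polynomial, the polychromate and the Tutte symmetric function. Second, Tutte's $V$-function, the universal multiplicative solution of the deletion--contraction recurrence, is almost complete.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the first things to ask about a graph polynomial $P$ is how much of the graph it remembers. A simple graph $G$ is \emph{$P$-unique} if every simple graph $H$ with $P(H)=P(G)$ is isomorphic to $G$. The polynomial is \emph{almost complete} if the proportion of $P$-unique graphs on $n$ labelled vertices tends to $1$.

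Bollob\'as, Pebody and Riordan \cite{BPR} conjectured that the Tutte polynomial, and even the chromatic polynomial, is almost complete. Bollob\'as and Riordan \cite{BR} introduced a much finer invariant, the strong polychromate, and made the same conjecture for it. For surveys see \cite{Noy,Mak}. Much of what is known is negative. Almost no graph is determined by its independence polynomial \cite{Noy,MR1}, and almost no planar graph is determined by its Tutte polynomial or its edge elimination polynomial \cite{MR2}. On the positive side, Xiang \cite{Xiang} recently proved by arithmetic methods that the spectra of a graph and of its complement together determine almost every graph. We know of no earlier result of this kind for a polynomial of the Tutte family.

Godlin, Katz and Makowsky \cite{GKM} compared the two usual ways of specifying a graph polynomial, by a subset expansion formula and by a linear recurrence relation. Their leading example is the Potts model
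\[
Z(G,q,v)=\sum_{A\subseteq E}q^{k(A)}v^{|A|},
\]
a form of the Tutte polynomial, where $k(A)$ is the number of components of $(V,A)$. Each way of specifying it has a classical extension.

In the subset expansion we may record the orders of the components $K$ of $(V,A)$. This gives the $U$-polynomial of Noble and Welsh \cite{NW},
\begin{equation}\label{eq:U}
U(G,\bar X,Y)=\sum_{A\subseteq E}Y^{|A|-|V|+k(A)}\prod_{K}X_{|V(K)|}.
\end{equation}
The number of its indeterminates grows with the graph, and in \cite[Section 7]{GKM} it serves as the example which is not definable in Second Order Logic $\SOL$. Among its substitution instances is the $r$-state Potts model in an external field,
\begin{equation}\label{eq:Zr}
Z_r(G,\bar x,z)=\sum_{V_1\sqcup\dots\sqcup V_r=V}\ \prod_{j=1}^r x_j^{|V_j|}z^{e(V_j)},
\end{equation}
where $e(S)$ is the number of edges inside $S$, and parts may be empty. For fixed $r$ this is a subset expansion formula in Monadic Second Order Logic $\MSOL$.

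In the recursive definition we may leave the initial conditions free. Consider, for multigraphs, the relations
\begin{equation}\label{eq:rec}
\begin{split}
P(G)&=P(G_{-e})+P(G_{/e})\qquad\text{if $e$ is not a loop},\\
P(G_1\sqcup G_2)&=P(G_1)\cdot P(G_2).
\end{split}
\end{equation}
Tutte \cite{Tutte} showed that their universal solution is the \emph{$V$-function}
\begin{equation}\label{eq:V}
\VV(G,v_0,v_1,\dots)=\sum_{A\subseteq E}\ \prod_{K}v_{|E(K)|-|V(K)|+1}.
\end{equation}
The substitution $v_j=qv^{j-1}$ gives back $v^{-|V|}Z(G,q,v)$. The strong polychromate determines both $U$ and $\VV$, see \cite{MN,KNSV}.

Our main result, Theorem \ref{th:main}, states that $Z_{1000}$ and $\VV$ are both almost complete. Either statement proves the conjecture of Bollob\'as and Riordan. The first shows that one spin system of fixed size is enough, and implies that $U$ is almost complete. The second shows that the recurrence of the Tutte polynomial determines almost every graph once its initial values on bouquets of loops are generic. The word ``almost'' is needed: there are non-isomorphic graphs of order $8$ with the same $U$-polynomial \cite{Mark}, and $\VV$ is constant on trees of a given order. We do not settle the conjecture for the Tutte polynomial itself.

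The proof runs as follows. As in the canonical labelling of Babai, Erd\H{o}s and Selkow \cite{BES}, we name each vertex by its neighbours in a small set $R$ of vertices of extreme degree. A polynomial does not show us these names. It gives only sums over all vertex sets $S$ of a given size, graded by the total degree of $S$. However, if two typical graphs differ, then the lowest sets on which they differ consist of $R$ and one or two further vertices. We separate the contributions of these sets by giving monochromatic edges a weight close to $-1$. The sums over the colourings of different vertex sets then become nearly orthogonal, and so can be used as fingerprints of these sets. This yields the low moments of the names, from which the names and the remaining edges follow.

Section \ref{se:prelim} expresses our polynomials as sums over colourings and reduces the problem to typical graphs. Section \ref{se:finger} introduces fingerprints and proves that they are nearly orthogonal. In Section \ref{se:typical} we define typical graphs and show that almost all graphs are typical. Section \ref{se:main} contains the main theorem and its proof. We derive its consequences in Section \ref{se:cor} and list open problems in Section \ref{se:conclu}.

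\section{Colourings and uniqueness}\label{se:prelim}

\subsection{Notation}
From now on graphs are simple. A \emph{random graph} is uniformly distributed among the graphs on a given vertex set. We write $d(v)$ for the degree of $v$, and $d(S)=\sum_{v\in S}d(v)$. For disjoint sets $S,S'$, the number of edges between them is $e(S,S')$. A subscript names the graph where necessary. Note that $d(S)-e(S)$ edges meet $S$.

The order $n$ is always large enough, and $C$ denotes an absolute constant which may change from line to line. We fix
\begin{equation}\label{eq:param}
k=\lfloor n^{1/12}\rfloor,\qquad g=k^{7/2},\qquad \eta=k^{-9/4},\qquad y_0=-\ee^{-\eta}.
\end{equation}
Thus $1\le|y_0^{-j}|\le2$ for $0\le j\le(k+2)^2$, whereas $|y_0|^{g}=\exp(-k^{5/4})$.

\subsection{Substitution instances}

\begin{lemma}\label{le:subst}
For every $r$, the polynomial $Z_r$ is a substitution instance of $U$, and
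\[
W_r(G,\bar z)=\sum_{V_1\sqcup\dots\sqcup V_r=V}\ \prod_{j=1}^r(z_j-1)^{-|V_j|}z_j^{e(V_j)}
\]
is a substitution instance of $\VV$. Each of $Z_r$ and $\VV$ determines $|V|$ and $|E|$.
\end{lemma}

\begin{proof}
The usual expansion of $z_j=1+(z_j-1)$ on each edge gives
\[
\sum_{V_1\sqcup\dots\sqcup V_r=V}\prod_j x_j^{|V_j|}z_j^{e(V_j)}
=\sum_{A\subseteq E}\prod_K\sum_j x_j^{|V(K)|}(z_j-1)^{|E(K)|}.
\]
So we put $Y=z-1$ and $X_i=(z-1)^{i-1}\sum_jx_j^i$ in \eqref{eq:U}, and $v_i=\sum_j(z_j-1)^{i-1}$ in \eqref{eq:V}. The degrees of $Z_r$ in $\bar x$ and in $z$ are $|V|$ and $|E|$. The degree of $\VV$ in $v_0$ is $|V|$, and $\VV(G,1,1,\dots)=2^{|E|}$.
\end{proof}

\subsection{From separation to uniqueness}
The next lemma allows us to assume that both graphs under comparison are typical.

\begin{lemma}\label{le:count}
Let $P$ be a graph invariant which determines the order. Let $\mathcal T$ be an isomorphism-closed class which contains a random graph of order $n$ with probability at least $1-\varepsilon$. If $P$ separates the non-isomorphic graphs of order $n$ in $\mathcal T$, then a random graph of order $n$ is $P$-unique with probability at least $1-2\varepsilon-O(n^22^{-n})$.
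\end{lemma}

\begin{proof}
Put $N=2^{\binom n2}/n!$. There are $(1+O(n^22^{-n}))N$ isomorphism classes of graphs of order $n$, see \cite[Chapter 9]{HP}. At least $(1-\varepsilon)N$ of them lie in $\mathcal T$, so at most $(\varepsilon+O(n^22^{-n}))N$ lie outside. Each class outside $\mathcal T$ shares its value of $P$ with at most one class inside. Hence at most twice that many classes fail to be $P$-unique. Each contains at most $n!$ labelled graphs.
\end{proof}

\section{Fingerprints of vertex sets}\label{se:finger}

\subsection{Random spins}
We treat the two polynomials together. In each case we choose a number $q$ of colours, an integer $\ell$, and a random pair $(x,z)$ of complex numbers, called a \emph{spin}.
\begin{description}
\item[Case $Z$] $q=998$, $\ell=72$, $z=y_0^{-1}$, and $x$ is uniform on the unit circle.
\item[Case $\VV$] $q=\lceil\ln^2n\rceil$, $\ell=\lceil3\log_2n\rceil$, and
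\[
z=-\ee^{\ii\theta},\qquad x=\frac{-2}{z-1}=\frac{\ee^{-\ii\theta/2}}{\cos(\theta/2)},
\]
where $\theta$ is uniform in $[-k^{-1/2},k^{-1/2}]$.
\end{description}
In both cases
\begin{equation}\label{eq:spin}
1\le|x|\le1+k^{-1},\qquad 1\le|z|\le1+k^{-2},\qquad |z+1|\le1/10.
\end{equation}
Let $(x_j,z_j)$, $j\in[q]$, be independent copies of $(x,z)$. We write $\EE_s$ for expectation over the spins, and $\EE$ for expectation over a random graph.

\begin{definition}[Fingerprint]
Let $T$ be a set of at most $k+2$ vertices of a graph. The \emph{weight} of a colouring $\sigma:T\to[q]$ and the \emph{fingerprint} of $T$ are
\[
w(\sigma)=\prod_{j=1}^qx_j^{|\sigma^{-1}(j)|}z_j^{e(\sigma^{-1}(j))},
\qquad F(T)=\sum_{\sigma:T\to[q]}w(\sigma).
\]
For colourings $\sigma$ of $T$ and $\sigma'$ of $T'$ put $\Gamma(\sigma,\sigma')=\EE_s[\overline{w(\sigma)}w(\sigma')]$, and
\[
\angl{T,T'}=q^{-|T|}\,\EE_s\big[\overline{F(T)}F(T')\big]=q^{-|T|}\sum_{\sigma,\sigma'}\Gamma(\sigma,\sigma').
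\]
We write $\angl{T,T'}=D(T,T')+X(T,T')$, where $D$ collects the terms in which $T=T'$ and $\sigma,\sigma'$ induce the same partition of $T$.
\end{definition}

By \eqref{eq:spin} we have $|w(\sigma)|\le5$. For $T\ne T'$ we have $D(T,T')=0$.

\begin{lemma}\label{le:diag}
If $k/2\le|T|\le k+2$, then $D(T,T)\ge1/2$ in every graph.
\end{lemma}

\begin{proof}
Fix $\sigma$, with colour classes $T_1,\dots,T_q$. Let $M$ be the Gram matrix of the random variables $x^{|T_j|}z^{e(T_j)}$, $j\in[q]$. The spins are independent and identically distributed, so $\sum_{\pi\in S_q}\Gamma(\sigma,\pi\circ\sigma)$ is the permanent of $M$. By Marcus's inequality \cite{Marcus}, the permanent of a positive semidefinite Hermitian matrix is at least the product of its diagonal entries. Here this product is at least $1$. Each $\sigma'$ with the same partition as $\sigma$ occurs equally often as $\pi\circ\sigma$, and exactly once if $\sigma$ is onto. So the sum of $\Gamma(\sigma,\sigma')$ over these $\sigma'$ is non-negative, and it is at least $1$ if $\sigma$ is onto. At least half of all colourings are onto.
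\end{proof}

We want to show that $X$ is very small in a random graph. Its second moment is a sum over quadruples of colourings, so we study these first.

\subsection{Quadruples of colourings}
Call $\CC\subseteq[q]^4$ an \emph{even code} if any two of its words agree in an even number of positions.

\begin{lemma}\label{le:code}
For $q\ge5$, an even code has at most $q^2$ words. If it has $q^2$ words, then the four positions can be split into two pairs such that any two words which agree in one position of a pair also agree in the other.
\end{lemma}

\begin{proof}
Let $\CC_a$ be the set of words with first letter $a$. Two distinct words of $\CC_a$ agree in exactly one further position. We use the standard sunflower argument. Suppose $|\CC_a|\ge5$. Comparing one word with four others, we find three words with a common letter in a further position, say position $2$. A word of $\CC_a$ with a different letter there would agree with each of the three in position $3$ or $4$. This is impossible, since in each of these positions it can agree with at most one of them. So all words of $\CC_a$ agree in position $2$, and they are pairwise different in position $3$ and in position $4$. Thus $|\CC_a|\le q$ for every $a$, and $|\CC|\le q^2$.

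If equality holds, then after reordering the positions $\CC_1=\{(1,b,j,\pi(j)):j\in[q]\}$ for a letter $b$ and a permutation $\pi$. Let $u\in\CC\setminus\CC_1$. If $u_2=b$, then $u$ agrees with each of these $q$ words in position $3$ or $4$, which is impossible. So $u$ differs from $(1,b,u_3,\pi(u_3))$ in the first two positions and agrees with it in the third. Hence $u_4=\pi(u_3)$. Therefore two words of $\CC$ agree in position $3$ exactly when they agree in position $4$. By parity the same holds for positions $1$ and $2$.
\end{proof}

Let $\omega$ be a quadruple of colourings, possibly with different domains. A pair of vertices is \emph{odd} if it is monochromatic in an odd number of the four colourings. Let $\odd(\omega)$ be the number of odd pairs. We say that $\omega$ is \emph{paired} on a set $I$, contained in all four domains, if the colourings can be split into two pairs so that the colourings in each pair induce the same partition of $I$.

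\begin{lemma}\label{le:unpaired}
Let $|I|=m$ with $k/2\le m\le k+2$. The sum of $2^{-\odd(\omega)}$ over all quadruples $\omega$ of colourings $I\to[q]$ which are not paired is at most $q^{2m}\exp(-m^{3/5})$.
\end{lemma}

\begin{proof}
A quadruple gives each vertex a word in $[q]^4$. Let $\CC$ be the set of words which occur at least $m^{2/3}$ times. Recall that $q=O(\log^2m)$.

If $\CC$ is not an even code, then $\odd(\omega)\ge m^{4/3}$. These quadruples contribute at most $q^{4m}2^{-m^{4/3}}$.

Next let $\CC$ be an even code with fewer than $q^2$ words. At most $q^4m^{2/3}$ vertices have a word outside $\CC$. The number of these quadruples is at most
\[
2^{q^4}(q^2-1)^m\sum_{j\le q^4m^{2/3}}(mq^4)^j\le q^{2m}\exp\big(-m/(2q^2)\big).
\]

Finally let $\CC$ be an even code with $q^2$ words. As $\omega$ is not paired, Lemma \ref{le:code} shows that the number $j$ of vertices with a word outside $\CC$ is positive. No even code is larger than $\CC$, so each such word agrees with some word of $\CC$ in an odd number of positions. Hence $\odd(\omega)\ge jm^{2/3}$, and the contribution is at most
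\[
2^{q^4}q^{2m}\sum_{j\ge1}\big(mq^42^{-m^{2/3}}\big)^j.
\]
The three bounds add up to less than $q^{2m}\exp(-m^{3/5})$.
\end{proof}

\subsection{Near orthogonality}

\begin{proposition}\label{pr:orth}
Suppose that $|T\cup T'|\le k+2$, $|T\cap T'|\ge k/2$, and that $T\setminus T'$ and $T'\setminus T$ have at most $\ell$ elements each. Then, in a random graph,
\[
\EE|X(T,T')|^2\le
\begin{cases}
Ck^{-498}&\text{in Case $Z$},\\
k^{-q/5}&\text{in Case $\VV$}.
\end{cases}
\]
\end{proposition}

\begin{proof}
We have $\EE|X|^2\le q^{-2|T|}\sum_\omega a(\omega)$. Here $\omega=(\sigma,\sigma',\tau,\tau')$, the pairs $(\sigma,\sigma')$ and $(\tau,\tau')$ range over the terms of $X$, and
$a(\omega)=\big|\EE\big[\Gamma(\sigma,\sigma')\overline{\Gamma(\tau,\tau')}\big]\big|$. We use two bounds:
\begin{equation}\label{eq:two}
a(\omega)\le C\,2^{-\odd(\omega)},\qquad a(\omega)\le C\,\EE|\Gamma(\sigma,\sigma')|.
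\end{equation}
The second follows from $|w|\le5$. For the first, write the product of the two $\Gamma$'s as an expectation over two independent families of spins, and fix the spins. The vertex weights contribute a bounded factor. The expectation over the graph factorizes over the pairs of vertices. A pair contributes $(1+\zeta)/2$, where $\zeta$ is a product with one factor, a value of $z$ or its conjugate, for each colouring in which the pair is monochromatic. By \eqref{eq:spin} this contribution has modulus at most $1/2$ for an odd pair, and at most $(1+k^{-2})^4$ for any pair. This proves \eqref{eq:two}.

Put $I=T\cap T'$. Every quadruple is of at least one of the following three kinds.

\smallskip
\emph{(a) $\omega$ is not paired on $I$.} A quadruple on $I$ has at most $q^{4\ell}$ extensions. By \eqref{eq:two} and Lemma \ref{le:unpaired}, these quadruples contribute at most $\exp(-\sqrt k)$ to $\EE|X|^2$.

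\smallskip
\emph{(b) On $I$, $\sigma$ is paired with $\sigma'$, and $\tau$ with $\tau'$.} By the definition of $X$ this requires $T\ne T'$. Suppose there is $u\in T\setminus T'$. For $v\in T\setminus\{u\}$, the pair $uv$ is odd if exactly one of $\sigma(v)=\sigma(u)$ and $\tau(v)=\tau(u)$ holds. For uniform $\sigma,\tau$ these events are independent, and each has probability at least $1/q$. Given $\sigma,\tau$, there are at most $(q!\,q^\ell)^2$ choices of $\sigma',\tau'$. If $T\subseteq T'$, we take $u\in T'\setminus T$ and exchange the roles, which costs a further factor $q^{2\ell}$. So the contribution is at most
\[
C(q!)^2q^{4\ell}\big(1-1/(2q)\big)^{k/2}\le\exp(-\sqrt k).
\]

\smallskip
\emph{(c) On $I$, $\sigma$ is paired with one of $\tau,\tau'$, and $\sigma'$ with the other.} Given $\sigma,\sigma'$, there are at most $2(q!\,q^\ell)^2$ choices of $\tau,\tau'$. So the contribution is at most $C(q!)^2q^{3\ell}\delta$, where $\delta$ is the mean of $\EE|\Gamma(\sigma,\sigma')|$ over all $\sigma,\sigma'$.

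In Case $Z$ we have $\Gamma(\sigma,\sigma')=0$ unless each colour is used equally often by $\sigma$ and $\sigma'$. The largest atom of the multinomial distribution is $O(k^{-(q-1)/2})$. So $\delta=O(k^{-498})$, which finishes this case.

In Case $\VV$, let $T_j$ and $T'_j$ be the colour classes of $\sigma$ and $\sigma'$, and put
$f_j=e(T'_j)-e(T_j)-(|T'_j|-|T_j|)/2$. Then
\[
|\Gamma(\sigma,\sigma')|=\prod_{j=1}^q\Big|\EE_s\big[\ee^{\ii\theta f_j}\cos(\theta/2)^{-|T_j|-|T'_j|}\big]\Big|
\le\prod_{j=1}^qC\min\{1,\sqrt k/|f_j|\}.
\]
The inequality follows by integration by parts, since the power of the cosine is bounded, and is monotone on each half of the range of $\theta$.

By the Chernoff bound, for all but a fraction $\exp(-\sqrt k)$ of the pairs $\sigma,\sigma'$, every set $T_i\cap T'_j$ has at least $k/(2q^2)$ elements. Fix such $\sigma,\sigma'$. The pairs of vertices joining $T_j\cap T'_1$ to $T_j\cap T'_2$ affect $f_j$ and no other $f_i$. Condition on the graph outside these $q$ sets of pairs. Then the $f_j$ are independent, and each is a constant minus a binomial variable with at least $k^2/(4q^4)$ trials. So $|f_j|\le k^{3/4}$ has probability at most $Cq^2k^{-1/4}$. It follows that
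\[
\delta\le(Cq^2k^{-1/4})^q+C\exp(-\sqrt k).
\]
Since $(q!)^2q^{3\ell}\le q^{3q}$ and $q=O(\log^2k)$, the total of (a), (b) and (c) is at most $k^{-q/5}$.
\end{proof}

\section{Typical graphs}\label{se:typical}

A graph of order $n$ \emph{has a gap} if its $k$-th and $(k+1)$-st smallest degrees differ by at least $g$. In this case $R$ denotes the set of the $k$ vertices of smallest degree. The \emph{name} of a vertex $v\notin R$ is the vector $\nu_v\in\{-1,1\}^R$ with $\nu_v(a)=-1$ exactly when $a$ is adjacent to $v$.

\begin{definition}[Typical graph]
Fix one of the two cases. A graph of order $n$ is \emph{typical} if the following hold.
\begin{enumerate}
\item[(T1)] All degrees are within $n^{3/5}$ of $n/2$. Every set of at least $3\log_2n$ vertices spans more than $\binom{72}2$ edges.
\item[(T2)] The graph has a gap. For distinct $a,a'\in R$, no other pair of vertices has degree sum $d(a)+d(a')$.
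\item[(T3)] $\big|\sum_{a\in R}\prod_{v\in Q}\nu_v(a)\big|\le k^{3/5}$ for all $Q\subseteq V\setminus R$ with $1\le|Q|\le4$.
\item[(T4)] We have
\[
\sum_{Q,J,B}\big|X\big(R\setminus J,\,(R\cup Q)\setminus B\big)\big|\le n^{-5},
\]
where $Q\subseteq V\setminus R$ has one or two elements, $J\subseteq R$ has at most $70$, and $B\subseteq R\cup Q$ has at most $\ell$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{pr:typical}
In both cases a random graph of order $n$ is typical with probability $1-O(n^{-1/25})$.
\end{proposition}

\begin{proof}
\emph{Condition (T1).} The bound on the degrees follows from Hoeffding's inequality. With $t=\lceil3\log_2n\rceil$, the expected number of $t$-sets with at most $\binom{72}2$ edges is at most $n^tt^C2^{-\binom t2}=O(1/n)$.

\smallskip
\emph{Condition (T2).} Put $p=k\ln n/n$. Define $\Delta>0$ by $\exp(-2\Delta^2/n)=p$, and put $d_0=n/2-\Delta$. A vertex is \emph{low} if its degree is at most $d_0$. Let $N,N'$ be independent binomial variables with $n-j$ fair trials, where $1\le j\le4$. Hoeffding's inequality gives
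\[
\PP(N\le d_0)=O(p),\qquad \PP(N+N'\le2d_0)=O(p^2).
\]
By Stirling's formula, $\PP(N=t)=\Theta(p/\sqrt n)$ for integers $t$ with $d_0-\sqrt{n/\ln n}\le t\le d_0$, and smaller values of $t$ are less likely. So the expected number of low vertices is $\Omega(k\sqrt{\ln n})$. The indicators of two vertices being low have covariance $\frac14\PP(N=\lfloor d_0\rfloor)^2=O(p^2/n)$, where $j=2$. By Chebyshev's inequality there are more than $k$ low vertices with probability $1-O(1/k)$.

Given the edges among $j\le4$ fixed vertices, their degrees are independent copies of $N$, each increased by at most $3$. Hence the expected number of pairs of low vertices whose degrees differ by less than $g$ is
\[
O\big(n^2\cdot p\cdot gp/\sqrt n\big)=O(k^{-1/2}\ln^2n)=O(n^{-1/25}).
\]
Likewise, the expected number of quadruples of distinct vertices $u,v,a,a'$, with $a,a'$ low and $d(u)+d(v)=d(a)+d(a')$, is
\[
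O\big(n^4\cdot p^2\cdot p\cdot p/\sqrt n\big)=O(k^{-2}\ln^4n).
\]
If there are more than $k$ low vertices and no such pairs or quadruples, then (T2) holds.

\smallskip
\emph{Conditions (T3) and (T4).} Here we must take care, because $R$ depends on the graph. Fix a set $Q$ of at most four vertices. For each $k$-set $R_0$ disjoint from $Q$, let $f_{R_0}\ge0$ be a function of $G[R_0\cup Q]$ with $\EE f_{R_0}\le\varepsilon$. Let $f=f_R$ if $G$ has a gap and $R\cap Q=\emptyset$, and $f=0$ otherwise. We claim that
\begin{equation}\label{eq:transfer}
\EE f\le\varepsilon.
\end{equation}
Let $\mathcal E(R_0)$ be the following event: after all edges inside $R_0\cup Q$ are deleted, every degree outside $R_0$ exceeds every degree in $R_0$ by more than $k+3$. This event is independent of $G[R_0\cup Q]$. The deletion lowers each degree by at most $k+3$. So $\mathcal E(R_0)$ holds if $G$ has a gap and $R=R_0$. It also forces $R_0$ to be the unique set of $k$ vertices of smallest degree in $G$, so the events $\mathcal E(R_0)$ are disjoint. Thus $\EE f\le\sum_{R_0}\PP(\mathcal E(R_0))\,\EE f_{R_0}\le\varepsilon$.

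By \eqref{eq:transfer} and Hoeffding's inequality, the probability that $G$ has a gap and violates (T3) is at most $2n^4\exp(-k^{1/5}/2)$.

In Case $Z$ the sum in (T4) has $O(n^2k^{70}k^{72})=O(k^{166})$ terms. By \eqref{eq:transfer} and Proposition \ref{pr:orth}, its expectation on the event of a gap is $O(k^{166-249})=O(n^{-6})$. In Case $\VV$ it has $\exp(O(\ln^2n))$ terms, and $k^{-q/10}=\exp(-\Omega(\ln^3n))$, so the same bound holds. By Markov's inequality, the probability that $G$ has a gap and violates (T4) is $O(1/n)$.
\end{proof}

\section{Main result}\label{se:main}

\begin{theorem}\label{th:main}
Let $P$ be the $V$-function $\VV$, or the polynomial $Z_r$ for some $r\ge1000$. Then a random graph of order $n$ is $P$-unique with probability $1-O(n^{-1/25})$. In particular, $P$ is almost complete.
\end{theorem}

Since $Z_r$ determines $Z_{1000}$, we may take $r=1000$. For the rest of this section $G$ and $H$ are graphs of order $n$ with $P(G)=P(H)$, both typical in the case which corresponds to $P$. By Lemma \ref{le:count} and Proposition \ref{pr:typical}, it is enough to prove that they are isomorphic. The next lemma is the only place where $P(G)=P(H)$ is used.

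\subsection{Sums over small vertex sets}

\begin{lemma}\label{le:local}
\begin{enumerate}
\item[(i)] For $s=1,2$, the polynomial $\sum_{|S|=s}y^{d(S)-2e(S)}$ is the same for $G$ and $H$.
\item[(ii)] Let $s\in\{k+1,k+2\}$ and $1\le b\le72$. There are numbers $\psi(i,j)$ and, for each outcome of the spins, a graph invariant $\Phi(A,y)$ whose values are Laurent polynomials in $y$, such that
\begin{equation}\label{eq:local}
\sum_{|S|=s}y^{d_G(S)}\Phi(G[S],y)=\sum_{|S|=s}y^{d_H(S)}\Phi(H[S],y).
\end{equation}
Moreover, the following hold for every induced subgraph $A$ of order $s$ of $G$ or $H$.
\begin{enumerate}
\item[(a)] All exponents in $\Phi(A,y)$ are at least $-s^2$, and the moduli of its coefficients add up to at most $\exp(k^{11/10})$.
\item[(b)] $\Phi(A,y_0)=y_0^{-|E(A)|}\sum_{B\subseteq V(A)}\psi(|B|,e(B))\,F(V(A)\setminus B)$.
\item[(c)] For $B\subseteq V(A)$, the number $\psi(|B|,e(B))$ has modulus at most $n^4$. It equals $y_0^{-e(B)}$ if $|B|=b$, and $0$ if $|B|>\ell$.
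\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
We use $q+2$ colours, called $0,*,1,\dots,q$. The vertices not coloured $0$ form the set $S$, and those coloured $*$ form the set $B$. By Lemma \ref{le:subst}, the graphs $G$ and $H$ have the same number $|E|$ of edges. Note that $|E|-e(V\setminus S)=d(S)-e(S)$.

\smallskip
\emph{Case $Z$.} Consider $y^{|E|}Z_{1000}(G,\bar x,y^{-1})$. The coefficient of $x_0^{n-s}x_*^s$ is the polynomial in (i). The coefficient of $x_0^{n-s}x_*^b$, evaluated at the values $x_1,\dots,x_q$ of the spins, is the left side of \eqref{eq:local}, with
\[
\Phi(A,y)=y^{-|E(A)|}\sum_{|B|=b}y^{-e(B)}
\sum_{T_1\sqcup\dots\sqcup T_q=V(A)\setminus B}\ \prod_{j=1}^qx_j^{|T_j|}y^{-e(T_j)}.
\]
Put $\psi(b,j)=y_0^{-j}$, and $\psi(i,j)=0$ for $i\ne b$. Then (a)--(c) hold.

\smallskip
\emph{Case $\VV$.} Now no indeterminate records $|S|$, but we can read it off from the exponent of $y$. Put $z_0=y^{-1}$. By Lemma \ref{le:subst}, for every $r\ge1$ the expression
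\[
y^{|E|}(y^{-1}-1)^n\,W_{r+1}(G)=\sum_{S\subseteq V}y^{d(S)-e(S)}(y^{-1}-1)^{|S|}\,W_r(G[S])
\]
is the same for $G$ and $H$. Here $W_r$ does not involve $y$. By (T1), if $|S|\le k+5$, then all exponents of $y$ in the term of $S$ are $|S|n/2+o(n)$. The number $d(S)-e(S)$ of edges meeting $S$ is monotone in $S$. So for larger sets all exponents are at least $(k+5)n/2-n-o(n)$. Thus, for $s\le k+2$, the exponents within $n/4$ of $sn/2$ come exactly from the sets of size $s$. Dividing by $(y^{-1}-1)^s$, we find that
\begin{equation}\label{eq:sized}
\sum_{|S|=s}y^{d(S)-e(S)}\,W_r(G[S])
\end{equation}
is the same for $G$ and $H$. Taking $r=1$, with the single colour $*$ and $z_*=y^{-1}$, gives (i).

For (ii) take $r=q+1$, and substitute the values $z_1,\dots,z_q$ of the spins. Since $x_j=-2/(z_j-1)$, we have
\begin{multline*}
(-2)^{s-b}(z_*-1)^b\,W_{q+1}(A)\\
=\sum_{B\subseteq V(A)}(-2)^{|B|-b}z_*^{e(B)}(z_*-1)^{b-|B|}F(V(A)\setminus B).
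\end{multline*}
Let $L$ be the linear functional which expands a function in powers of $z_*$ at $0$, discards the terms of degree above $\binom{72}2$, and then puts $z_*=y_0^{-1}$. Define
\begin{align*}
\psi(i,j)&=(-2)^{i-b}L\big[z_*^j(z_*-1)^{b-i}\big],\\
\Phi(A,y)&=y^{-|E(A)|}\sum_{B\subseteq V(A)}\psi(|B|,e(B))F(V(A)\setminus B).
\end{align*}
Then (b) holds, and \eqref{eq:local} follows from \eqref{eq:sized}. If $|B|=b$, then $e(B)\le\binom{72}2$, so $\psi(b,e(B))=y_0^{-e(B)}$. If $|B|>\ell$, then $e(B)>\binom{72}2$ by (T1), so $\psi(|B|,e(B))=0$. For $i\le\ell$ we have $|\psi(i,j)|\le2^\ell\ell^C\le n^4$. This proves (c). Finally, $5n^4(q+1)^s\le\exp(k^{11/10})$ gives (a).
\end{proof}

\subsection{The lowest defect}
By Lemma \ref{le:local}(i) with $s=1$, the graphs $G$ and $H$ have the same degree sequence. For $Z_2$ this was observed in \cite{AM}. We identify the two vertex sets by a bijection which preserves degrees. Then $R$ is the same set in both graphs. For $s=2$ we have
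\[
\sum_{|S|=2}y^{d(S)-2e(S)}=\sum_{|S|=2}y^{d(S)}+(y^{-2}-1)\sum_{uv\in E}y^{d(u)+d(v)}.
\]
So the last sum is the same for $G$ and $H$. By (T2) it determines the edges inside $R$. Hence $G[R]=H[R]$, for every such identification.

Write $\nu_v$ and $\nu'_v$ for the names of $v$ in $G$ and in $H$. Call $v\notin R$ \emph{bad} if $\nu_v\ne\nu'_v$. Among the identifications which preserve degrees we choose one with the fewest bad vertices.

\begin{definition}[Defect]
Let $\BB_1$ consist of the sets $\{v\}$ with $v$ bad. Let $\BB_2$ consist of the pairs $\{u,v\}\subseteq V\setminus R$ which contain no bad vertex and are an edge in exactly one of $G$ and $H$. The members of $\BB_1\cup\BB_2$ are called \emph{defects}.
\end{definition}

Every set $S$ with $G[S]\ne H[S]$ contains a defect. So we have to show that there are no defects. Suppose that there is one.

Let $d_*$ be the midpoint of the gap, and call $\lambda(S)=\sum_{v\in S}|d(v)-d_*|$ the \emph{height} of $S$. Each vertex has height at least $g/2$. Choose a defect $Q_0$ of least height, and put $h=|Q_0|$. For $Q\in\BB_h$ we have $d(Q)\ge d(Q_0)$, and we put
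\[
c_Q=y_0^{\,d(Q)-d(Q_0)-e_G(Q,R)-2e_G(Q)},\qquad
c'_Q=y_0^{\,d(Q)-d(Q_0)-e_H(Q,R)-2e_H(Q)}.
\]
These numbers have modulus at most $2$. For $Q=Q_0$ they have modulus at least $1$.

\begin{lemma}[Moments]\label{le:moments}
For every $J\subseteq R$ with $|J|\le70$,
\begin{equation}\label{eq:moments}
\sum_{Q\in\BB_h}\Big(c_Q\,y_0^{-e_G(Q,J)}-c'_Q\,y_0^{-e_H(Q,J)}\Big)=O(1/n).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{le:local}(ii) with $s=k+h$ and $b=|J|+h$. In \eqref{eq:local}, the sets with $G[S]=H[S]$ cancel. Any other set $S$ contains a defect $Q$. Since $|S|=|R\cup Q_0|$, we have
\[
d(S)-d(R\cup Q_0)=\lambda(S\triangle R)-\lambda(Q_0)\ge\lambda\big((S\triangle R)\setminus Q\big).
\]
So either $S=R\cup Q$ with $Q\in\BB_h$, or $d(S)\ge d(R\cup Q_0)+g/2$. By \eqref{eq:local} and (a), the Laurent polynomial
\[
\Psi(y)=\sum_{Q\in\BB_h}y^{d(Q)-d(Q_0)}\big(\Phi(G[R\cup Q],y)-\Phi(H[R\cup Q],y)\big)
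\]
therefore has no exponent below $g/2-s^2$. The moduli of its coefficients add up to at most $2n^2\exp(k^{11/10})$. Hence \eqref{eq:param} gives $|\Psi(y_0)|\le\exp(-k^{6/5})$ for every outcome of the spins.

Put $T=R\setminus J$. Its fingerprint is the same in $G$ and $H$. Multiply $\Psi(y_0)$ by $q^{-|T|}\overline{F(T)}$, which has modulus at most $5$, and average over the spins. By (b), the result is the difference between
\[
\sum_{Q\in\BB_h}y_0^{\,d(Q)-d(Q_0)-e(R\cup Q)}\sum_{B\subseteq R\cup Q}\psi(|B|,e(B))\,\angl{T,(R\cup Q)\setminus B}
\]
computed in $G$ and computed in $H$. Split each bracket as $D+X$. By (c) and (T4), the terms $X$ contribute $O(n^4\cdot n^{-5})$. The term $D$ vanishes unless $B=J\cup Q$. In that case $\psi(|B|,e(B))=y_0^{-e(J\cup Q)}$, and
\[
e(R\cup Q)+e(J\cup Q)=e(R)+e(J)+e(Q,R)+2e(Q)+e(Q,J).
\]
So the terms $D$ contribute the left side of \eqref{eq:moments}, multiplied by $y_0^{-e(R)-e(J)}D(T,T)$. This factor is the same in both graphs, and has modulus at least $1/2$ by Lemma \ref{le:diag}.
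\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
We show that \eqref{eq:moments} is impossible for both values of $h$. For a vector $\xi$ indexed by $R$ we write $\xi^J=\prod_{a\in J}\xi(a)$.

\medskip
\emph{The lowest defect is a vertex.} Let $h=1$. All sums below are over the bad vertices. The argument is a robust form of the uniqueness of orthogonal tensor decompositions, cf.\ \cite{AGHKT}.

Put $\beta=(\ee^\eta-1)/2$. Then $\nu_v(a)=(y_0^{-e_G(v,a)}+\beta)/(1+\beta)$, and likewise in $H$. So $\nu_v^J$ is a convex combination of the numbers $y_0^{-e_G(v,J')}$ with $J'\subseteq J$. Its coefficients depend neither on $v$ nor on the graph. Thus \eqref{eq:moments} gives
\[
\sum_v\big(c_v\nu_v^J-c'_v(\nu'_v)^J\big)=O(1/n)\qquad\text{for }|J|\le70.
\]
By the symmetry between $G$ and $H$, we may assume that the largest modulus among all $c_v$ and $c'_v$ is attained by some $c_u$. Then $|c_u|\ge1$. Write $\mu\cdot\nu=k^{-1}\sum_a\mu(a)\nu(a)$. As a function of a sign vector $\nu$, the power $(\nu_u\cdot\nu)^t$ is an average of monomials $\pm\nu^J$ with $|J|\le t$. Hence
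\[
\sum_vc_v(\nu_u\cdot\nu_v)^t=\sum_vc'_v(\nu_u\cdot\nu'_v)^t+O(1/n)\qquad\text{for }t=69,70.
\]
By (T3), $|\nu_u\cdot\nu_v|\le k^{-2/5}$ for $v\ne u$, so the left side is $c_u+O(1/n)$. With $\rho_v=\nu_u\cdot\nu'_v$ we obtain
\begin{equation}\label{eq:rho}
\sum_v\frac{c'_v}{c_u}\,\rho_v^t=1+O(1/n)\qquad\text{for }t=69,70.
\end{equation}

By (T3) for $H$, the unit vectors $(\nu'_v/\sqrt k)^{\otimes34}$ have pairwise inner products at most $k^{-68/5}$. So the largest eigenvalue of their Gram matrix is at most $1+nk^{-68/5}=1+O(k^{-8/5})$. Testing them against the unit vector $(\nu_u/\sqrt k)^{\otimes34}$ gives $\sum_v\rho_v^{68}\le1+O(k^{-8/5})$. Since $|c'_v/c_u|\le1$, equation \eqref{eq:rho} with $t=70$ yields $\max_v\rho_v^2\ge1-O(k^{-8/5})$. But $|\rho_v|<1$ implies $|\rho_v|\le1-2/k$. Hence $\nu'_v=\pm\nu_u$ for some bad vertex $v$.

By (T3) for $H$, the other terms of \eqref{eq:rho} now add up to $O(1/n)$. Comparing $t=69$ with $t=70$ shows that $\nu'_v=\nu_u$, and that
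\[
y_0^{\,d(v)-d(u)}=c'_v/c_u=1+O(1/n).
\]
As $|y_0|=\ee^{-\eta}$ and $n\eta\to\infty$, this forces $d(v)=d(u)$. Since $u$ is bad, $v\ne u$. Now exchange $u$ and $v$ in $H$. Degrees are preserved, $u$ is no longer bad, and no new bad vertex appears. This contradicts the choice of the identification.

\medskip
\emph{The lowest defect is a pair.} Let $h=2$. A pair $Q\in\BB_2$ has the same edges to $R$ in both graphs. Define
\[
\xi_Q(a)=y_0^{-e(Q,a)}\prod_{v\in Q_0}\nu_v(a)=\ee^{\eta\,e(Q,a)}\prod_{v\in Q\triangle Q_0}\nu_v(a)\qquad(a\in R),
\]
and let $s_t(\xi)=\sum_{|J|=t}\xi^J$ be the elementary symmetric polynomial. Multiply \eqref{eq:moments} by $\prod_{v\in Q_0}\nu_v^J$ and sum over all $J$ of size $70$. This gives
\begin{equation}\label{eq:pairs}
\sum_{Q\in\BB_2}(c_Q-c'_Q)\,s_{70}(\xi_Q)=O(k^{58}).
\end{equation}
One of $c_{Q_0},c'_{Q_0}$ is $\ee^{2\eta}$ times the other, and all entries of $\xi_{Q_0}$ are at least $1$. So the term of $Q_0$ has modulus at least $2\eta\binom k{70}\ge k^{67}$.

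Let $Q\ne Q_0$, and let $p_j$ be the $j$-th power sum of the entries of $\xi_Q$. By (T3), $|p_1|\le k^{3/5}+3\eta k\le2k^{3/5}$. For $j\ge2$ we have $|p_j|\le2^jk\le(2k^{3/5})^j$. Newton's identities $ts_t=\sum_{j=1}^t(-1)^{j-1}s_{t-j}p_j$ give $|s_t(\xi_Q)|\le(2k^{3/5})^t$ by induction. So the terms with $Q\ne Q_0$ add up to $O(n^2k^{42})=O(k^{66})$. This contradicts \eqref{eq:pairs}.

\medskip
Hence there are no defects, and $G$ and $H$ are isomorphic. \qed

\section{Derivations of other almost complete invariants}\label{se:cor}

Brylawski's \emph{polychromate} \cite{Bry} counts the partitions of $V$ by the sizes of their blocks and the total number of edges inside blocks. It is equivalent to $U$ \cite{Sar}, and so is Stanley's \emph{Tutte symmetric function} \cite{Stanley,NW}, which is \eqref{eq:Zr} with infinitely many colours. The \emph{strong polychromate} \cite{BR} refines the polychromate by recording the number of edges in each block separately. Each of these invariants determines $Z_{1000}$, so Theorem \ref{th:main} gives the following.

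\begin{corollary}
The $U$-polynomial, the polychromate and the Tutte symmetric function are almost complete. So is the strong polychromate, as conjectured by Bollob\'as and Riordan.
\end{corollary}

For the same reason, the homomorphism polynomial of order $1000$ of \cite{Mark} is almost complete. In the framework of \cite{GKM}, the theorem says that on almost all graphs the undefinable polynomial $U$ carries no more information than one of its $\MSOL$-definable substitution instances.

Both polynomials of Theorem \ref{th:main} have integer coefficients. Evaluating them at algebraically independent positive reals therefore loses no information.

\begin{corollary}
\begin{enumerate}
\item[(i)] There is a weighted graph on $1000$ vertices, with loops and with positive weights on its vertices and edges, such that almost every graph is determined by the weighted number of its homomorphisms into it.
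\item[(ii)] There is a real-valued solution of the recurrence \eqref{eq:rec} which determines almost every graph.
\end{enumerate}
\end{corollary}

\section{Conclusion and open problems}\label{se:conclu}

By Theorem \ref{th:main}, each of the two definitions of the Tutte polynomial becomes almost complete after one classical extension. For the subset expansion this is an external field, and for the recurrence it is a free choice of initial values.

Our method does not reach the Tutte polynomial itself. It separates possible defects by linear functionals, and about $n^{3/2}$ pairs of vertices can share a degree sum. The freedom to give different colours different weights is what supplies enough functionals. The Tutte polynomial treats all colours alike, and the conjecture of \cite{BPR} remains open. The universal edge elimination polynomial $\xi$, see \cite[Section 6]{GKM}, lies between the Tutte polynomial and $U$.

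\begin{oproblem}
Is $\xi$ almost complete?
\end{oproblem}

We made no attempt to optimize the number $1000$.

\begin{oproblem}
What is the least $r$ for which $Z_r$ is almost complete? In particular, is the bivariate Ising polynomial $Z_2$ of \cite{AM} almost complete?
\end{oproblem}

Our proof starts from the vertices of extreme degree, so it says nothing about regular graphs.

\begin{oproblem}
Does $U$, or $\VV$, determine almost every cubic graph?
\end{oproblem}

\end{document}
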